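# Hyperbolic free-by-cyclic groups have conformal dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a hyperbolic group whose boundary has Ahlfors regular conformal dimension $Q>1$. We prove that the reduced second $\ell^p$-cohomology of $G$ is nonzero for $\max(1,Q/2)<p<Q$. It follows that every hyperbolic free-by-cyclic group has conformal dimension exactly $2$, and that every hyperbolic one-relator group has conformal dimension at most $2$.

## 1. Introduction

For a non-elementary hyperbolic group $G$, let $Q(G)$ be the Ahlfors regular conformal dimension of $\partial G$. Let $\bar H^k_p(G)$ be its reduced $\ell^p$-cohomology: the $\ell^p$ cocycles on a contractible Rips complex, modulo the closure of the coboundaries of $\ell^p$ cochains. The $\ell^2$-Betti number $b_k^{(2)}(G)$ vanishes exactly when $\bar H^k_2(G)=0$.

The quasi-isometry classification of the hyperbolic groups $F_n\rtimes\mathbb Z$ is open [AHS]. When the monodromy is fully irreducible, the boundary is always the Menger curve [KK], so the natural invariant to try is conformal dimension. We determine it.

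### Previous results

* The bound $Q(F_n\rtimes\mathbb Z)\ge2$ follows from work of Lück [L] and Bourdon–Pajot [BP]. We know of no earlier upper bound independent of the group, and of no example whose exact value was known.
* Mackay [M] used round trees and branching walls to show that random few-relator groups have conformal dimension $2+o(1)$.
* Bourdon–Kleiner [BK] characterised $Q(G)$ as the threshold at which continuous first $\ell^p$-cohomology separates boundary points. The threshold for non-vanishing of $\bar H^1_p$ can be strictly smaller [BP].
* Bourdon [B, Théorème A] proved that second $\ell^p$-cohomology vanishes for $p>\max(1,Q(G))$. This was known to be sharp in special geometries, such as real hyperbolic spaces [P] and Fuchsian buildings [LN].
* The recently announced proof of Cannon's conjecture [O] gives $Q(G)=2$ when $\partial G=S^2$. It uses planar duality, whereas boundaries of hyperbolic free-by-cyclic groups are non-planar [AHS].

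### New results

**Theorem 1.** *Let $G$ be the mapping torus of an injective endomorphism of a nontrivial finitely generated free group. If $G$ is hyperbolic, then $Q(G)=2$. In particular, this holds for every hyperbolic group $F_n\rtimes\mathbb Z$, $n\ge 2$.*

We deduce this from a converse to Bourdon's theorem, valid for all hyperbolic groups.

**Theorem 2.** *Let $G$ be hyperbolic with $Q=Q(G)>1$. Then*
$$\bar H^2_p(G)\neq0\qquad\text{for }\max(1,Q/2)<p<Q.$$
*Together with* [B], *this gives $Q(G)=\sup\{p:\bar H^2_p(G)\ne0\}$.*

The interval is sharp for closed real hyperbolic manifolds [P].

**Corollary 3.** *Let $G$ be non-elementary hyperbolic.*

1. *If $b_2^{(2)}(G)=0$, then $Q(G)\notin(2,4)$.*
2. *If $b_2^{(2)}(G)=0$ and $\operatorname{cd}_{\mathbb Q}G\le2$, then $Q(G)\le2$. If also $b_1^{(2)}(G)=0$, then $Q(G)=2$.*
3. *If $G$ is a one-relator group, then $Q(G)\le2$. Equality holds if $G=\langle a,b\mid r\rangle$ with $r$ nontrivial and not a proper power.*

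Thus, for random groups with two generators and one relator, Mackay's $2+o(1)$ is exactly $2$. We do not decide whether the conformal dimension is attained.

### The idea

The key object of [M] is the round tree, a branching family of half-planes, or *sheets*, in the Cayley complex. Vertical branching $V$ and horizontal branching $H$ give $Q\ge1+\log V/\log H$. The average of the sheets is a 2-chain with coefficient $V^{-k}$ on about $(VH)^k$ cells of generation $k$. It pairs with $\ell^p$ cochains precisely when $p<1+\log V/\log H$. So Mackay's exponent is a threshold in degree two. Related averaging goes back to Gromov and appears in [B, LN].

We use this correspondence in reverse. Every path in the boundary spans a sheet. If $\bar H^2_p(G)=0$, all sheets satisfy a common linear inequality with small $\ell^p$ coefficients. We use it to grow a weighted tree of cells inside each sheet, and these trees bound the modulus of the family of all paths.

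The strategy of improving a nearly optimal metric is in the spirit of Keith–Laakso [KL]. We treat paths as discrete versions of Ambrosio–Kirchheim currents, and the potential in §6 plays the role of a Margulis function.

## 2. Deduction of Theorem 1 and Corollary 3

Part 1 of the corollary is Theorem 2 with $p=2$.

For part 2, the rational chain complex of the Rips complex is equivariantly chain homotopy equivalent to a resolution $0\to P_2\to P_1\to P_0$ by finitely generated projective $\mathbb QG$-modules. So $\bar H^2_p(G)=0$ means that
$$\operatorname{Hom}_G(P_1,\ell^pG)\to\operatorname{Hom}_G(P_2,\ell^pG)$$
has dense image. For $p\ge2$, the inclusion $\operatorname{Hom}_G(P_2,\ell^2G)\subset\operatorname{Hom}_G(P_2,\ell^pG)$ is continuous with dense image. Hence $b_2^{(2)}(G)=0$ implies $\bar H_p^2(G)=0$ for all $p\ge2$, and Theorem 2 gives $Q(G)\le2$. On the other hand, $\bar H^1_p(G)\ne0$ for $p>\max(1,Q(G))$ by [BP]. So $b_1^{(2)}(G)=0$ gives $Q(G)\ge2$.

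One-relator groups have $\operatorname{cd}_{\mathbb Q}\le2$ by Lyndon's theorem. They have $b_2^{(2)}=0$, and in the stated two-generator case also $b_1^{(2)}=0$ [DL]. This gives part 3.

The groups in Theorem 1 are non-elementary. Each is the fundamental group of an aspherical 2-complex, the mapping torus of a graph map, and all its $\ell^2$-Betti numbers vanish [L]. So part 2 applies. ∎

The rest of the paper proves Theorem 2.

## 3. Set-up

Suppose that $\max(1,Q/2)<p<Q$ and $\bar H^2_p(G)=0$. Choose $\theta\in(0,1/4)$ with $(1-4\theta)Q>p$. Then choose $q<Q<s$ so close to $Q$ that
$$(1-4\theta)q\ge p,\qquad(1+\theta/p)q>s,\qquad s<2p.\tag{1}$$
Fix $s/p<\beta<\beta'<2$. Give $Z=\partial G$ an Ahlfors regular metric $d$ of dimension at most $s$ and diameter less than $1$, quasisymmetric to a visual metric. We shall reach the contradiction $Q\le q$.

The letters $C,c$ denote positive constants that may change from line to line. They depend only on $G$, $d$, these exponents and the choices made in this section.

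### The filling

For $k\ge0$, let $V_k\subset Z$ be a maximal $2^{-k}$-separated set, and put $V=\bigsqcup_kV_k$. A vertex $x\in V_k$ has *level* $|x|=k$ and *radius* $r_x=2^{-k}$. We also write $x$ for the underlying point of $Z$. By regularity,
$$\#\{y\in V_k:d(y,\xi)\le r\}\le C(1+2^kr)^s.\tag{2}$$

The set $V$ is the vertex set of the hyperbolic filling of $(Z,d)$, which is quasi-isometric to $G$ [BP, BS]. Since $G$ is non-amenable, the quasi-isometry is at bounded distance from a bijection [W]. We use this bijection to **identify $V$ with $G$**, with $V_0=\{1\}$.

Write $D$ for the word metric, $(y|z)_x$ for its Gromov product, and $\delta_0$ for its hyperbolicity constant. Say that $v$ is *above* $y$ if $r_v\ge r_y$ and $d(v,y)<r_v$. The standard description of geodesics in a filling and the Morse lemma give the following.

* **(G1)** $1+D(x,y)$ is comparable to $1+\big||x|-|y|\big|+\log\big(1+d(x,y)/\max(r_x,r_y)\big)$.
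* **(G2)** A word geodesic $[y,z]$ is at Hausdorff distance at most $C$ from the set of vertices $v$ above $y$ or $z$ with $r_v\le\max(r_y,r_z,d(y,z))$.

Put $U_L(x)=\{y:(1|y)_x\le L\}$. By (G2), membership in $U_L(x)$ is quantitatively equivalent to a bound $\max(r_y,d(x,y))\le Ar_x$.

At each level, normalise the functions
$$\xi\mapsto(2r_x-d(\xi,x))_+\cdot\min\big(r_x,\ d(\xi,V_{|x|}\setminus\{x\})\big)$$
to have sum $1$. This gives a partition of unity $(\varphi_x)$. Each $\varphi_x$ is $C/r_x$-Lipschitz, vanishes outside $B(x,2r_x)$, and satisfies $\varphi_x(x)=1$.

### The modulus criterion

A *crossing at $o\in V$ of level $n$* is a sequence of distinct points $\xi_0,\dots,\xi_N\in V_n\cap B(o,3r_o)$ with
$$d(\xi_{i-1},\xi_i)\le3\cdot2^{-n},\qquad d(\xi_0,\xi_N)\ge r_o/2.$$
Let $M(o,n)$ be the infimum of $\sum_v\alpha(v)^q$ over functions $\alpha:V_n\to[0,\infty)$ with $\sum_i\alpha(\xi_i)\ge1$ for every such crossing.

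**Criterion** (Carrasco Piaggio [C], also Keith–Kleiner; see [Mu]). *If $\sup_oM(o,|o|+k)\to0$ as $k\to\infty$, then $Q\le q$.*

The published statements use chains across annuli, with a larger step constant. Such a chain becomes a crossing after truncating it, moving it to a net a fixed number of levels coarser, and erasing loops. This costs only a bounded factor in modulus.

### Test cocycles

Fix a contractible Rips complex of $G$, with parameter large enough to contain the simplices of uniformly bounded diameter used in Lemma 7. For a 2-chain or 2-cochain $\omega$, write
$$|\omega|(y)=\sum_{\sigma\ni y}|\omega(\sigma)|.$$

A *test function at $x$* is a $1/r_x$-Lipschitz function $f:Z\to[-1,1]$ vanishing outside $B(x,6r_x)$. Define $\tilde f$ on $V$ by $\tilde f(y)=f(y)$ if $|y|>|x|$, and $\tilde f(y)=0$ otherwise. For test functions $f,g$ at $x$, put
$$a_{f,g}(y,y')=\tfrac12\big(\tilde f(y)\tilde g(y')-\tilde f(y')\tilde g(y)\big).$$
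We call the coboundary $\omega=\delta a_{f,g}$ a *test cocycle at $x$*. Its value on a simplex is the signed area of the triangle spanned by the images of the vertices under $(\tilde f,\tilde g)$. Therefore, for a constant $L$,
$$|\omega|(y)\le h(x,y):=C(r_y/r_x)^2\,\mathbf 1_{U_L(x)}(y).\tag{3}$$

Call a kernel $b:V\times V\to[0,\infty)$ *$p$-tight* if
$$\sup_x\sum_{D(x,y)>R}b(x,y)^p\to0\qquad\text{as }R\to\infty.$$
By (G1), $h(x,y)\le C2^{-cD(x,y)}$. By (2) and $s<2p$, the kernel $h$ is $p$-tight. In particular, test cocycles lie in $\ell^p$.

### Descendants

Fix $\Lambda\ge100$ such that $d(x,y)\le\Lambda r_x/2$ for all $y\in U_{L+\delta_0}(x)$. We use the following notation.

* $y\prec x$ means that $y\ne x$ and $d(x,y)+\Lambda r_y\le\Lambda r_x$. This relation is transitive and forces $|y|>|x|$.
* $x$ and $y$ are *apart* if $d(x,y)>\Lambda(r_x+r_y)$. This persists if $x$ is replaced by any $x'\prec x$.
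* $\mathcal N(x)=\{y:|y|>|x|,\ d(x,y)\le\Lambda r_x/2\}$.
* $\mathrm{Ch}_T(x)=\{y\in V_{|x|+T}:d(x,y)\le7r_x\}$, for $T\ge1$.

Thus $\mathrm{Ch}_T(x)\subset\mathcal N(x)\subset\{y:y\prec x\}$. There is a constant $L_1$ such that
$$(w|z)_x\le L_1\qquad\text{whenever }w\in\mathcal N(x)\text{ and }z\not\prec x.\tag{4}$$
Indeed, either $r_z\ge r_x/4$, or $d(x,z)>\frac78\Lambda r_x$ and hence $d(w,z)\ge r_x$. In both cases (G2) shows that $[w,z]$ passes near $x$.

For a kernel $b$ supported on pairs $y\prec x$, let $b^*(x,y)$ be the maximum of $\prod_ib(x_{i-1},x_i)$ over chains $x=x_0\succ\dots\succ x_k=y$ with $k\ge1$. Put $b^*(x,y)=0$ if there is no such chain. Then $b^*(x,y)b^*(y,z)\le b^*(x,z)$.

**Lemma 4.** *If $b$ is $p$-tight and $\sum_yb(x,y)^p\le1/2$ for all $x$, then $b^*$ is $p$-tight and $\sum_yb^*(x,y)^p\le1$. The same holds with $q$ in place of $p$.*

*Proof.* Chains of $k$ steps contribute at most $2^{-k}$ to the sum. A chain of at most $k$ steps that travels further than $kR$ has a step longer than $R$. ∎

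## 4. Using the vanishing of cohomology

**Lemma 5.** *For every $\varepsilon>0$ there are $R$, a function $\rho:G\to[0,\infty)$, and a $p$-tight kernel $e$ supported on pairs $y\in\mathcal N(x)$, with*
$$\|\rho\|_p\le\varepsilon,\qquad\|e(x,\cdot)\|_p\le\varepsilon,\qquad e(x,y)\le C2^{-cD(x,y)},$$
*and with the following property. For each test cocycle $\omega$ at any $x$, there is a 1-cochain $a$ supported in the $D$-ball of radius $R$ about $x$ such that*
$$|\omega-\delta a|(y)\le\rho(x^{-1}y)+e(x,y)\qquad\text{for all }y.$$
*The constants $C,c$ do not depend on $\varepsilon$.*

*Proof.* It suffices to obtain norms at most $C\varepsilon$.

*Finitely many cocycles at each vertex.* Choose $\eta>0$ so that $e_1=\min(\eta,2h)$ satisfies $\|e_1(x,\cdot)\|_p\le\varepsilon$ for all $x$. By (3), the test cocycles at $x$ are totally bounded in the supremum norm, uniformly in $x$. So there is a set $\Omega_x$ of at most $m_0=m_0(\eta)$ of them such that every test cocycle $\omega$ at $x$ satisfies $|\omega-\omega'|\le e_1(x,\cdot)$ for some $\omega'\in\Omega_x$.

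*Finitely many up to translation.* Using geodesic prefixes of $x^{-1}$, partition $G$ into finitely many classes so that distinct $x,x'$ in one class satisfy $(x^{-1}|x'^{-1})_1>L+\delta_0$. Hyperbolicity then gives
$$xx'^{-1}U_L(x')\subset U_{L+\delta_0}(x).\tag{5}$$
Since $h$ is bounded and $p$-tight, the translates $x^{-1}\omega'$, for $x\in G$ and $\omega'\in\Omega_x$, form a totally bounded subset of $\ell^p$. Take a finite net among the translates arising from each class. We obtain cocycles $\omega_1,\dots,\omega_k$ such that each $\omega'\in\Omega_x$ has an associated $\omega_j$, arising from the class of $x$, with
$$\big\|\,|\omega'-x\omega_j|\,\big\|_p\le\varepsilon/m_0.$$
Let $e_2(x,y)$ be the maximum of $|\omega'-x\omega_j|(y)$ over $\omega'\in\Omega_x$. Then $\|e_2(x,\cdot)\|_p\le\varepsilon$. By (3), $e_2$ is $p$-tight and $e_2(x,y)\le C2^{-cD(x,y)}$. By (5), $e_2(x,\cdot)$ is supported in $U_{L+\delta_0}(x)$.

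*Approximate primitives.* Since $\bar H^2_p(G)=0$, there are finitely supported 1-cochains $a_j$ for which $\rho=\sum_j|\omega_j-\delta a_j|$ has $\|\rho\|_p\le\varepsilon$. The required inequality holds with $a=xa_j$ and $e=e_1+e_2$.

Finally, every $y\in U_{L+\delta_0}(x)\setminus\mathcal N(x)$ has $|y|\le|x|$, and hence $D(x,y)\le C$. Delete these entries of $e$, and add $2\varepsilon$ to $\rho$ on the ball of radius $C$ about $1$. ∎

## 5. The sheet spanned by a path

Fix a crossing $\xi_0,\dots,\xi_N$ at $o$ of level $n$, with $n-|o|$ large. No constant will depend on the crossing, on $o$, or on $n$. Put
$$J(f,g)=\sum_{i=1}^N\frac{f(\xi_{i-1})+f(\xi_i)}2\,\big(g(\xi_i)-g(\xi_{i-1})\big).$$
If $fg$ vanishes at $\xi_0$ and $\xi_N$, then
$$J(f,g)=\tfrac12\sum_i\big(f(\xi_{i-1})g(\xi_i)-f(\xi_i)g(\xi_{i-1})\big)=-J(g,f).\tag{6}$$

Call $x$ *interior* if $d(x,\{\xi_0,\xi_N\})>2\Lambda r_x$. If $x$ is interior and $y\prec x$, then
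$$d(y,\{\xi_0,\xi_N\})>\Lambda(r_x+r_y),\tag{7}$$
so $y$ is interior. For interior $x$ with $|x|\le n$, define
$$u(x)=\sup\{|J(f,g)|:f,g\text{ test functions at }x\}.$$
Put $u(x)=0$ for all other $x$. Then $u$ has finite support.

Let $w$ be interior with $|w|\le n$. If $|f|\le A$, $\operatorname{Lip}f\le A/r_w$ and $\operatorname{Lip}g\le A'/r_w$, then
$$|J(\varphi_wf,g)|\le CAA'u(w).\tag{8}$$
To see this, note that only steps inside $B(w,5r_w)$ contribute. We may therefore replace $g$ by $\chi\cdot(g-g(w))$, where $\chi$ is a test function at $w$ equal to $1$ on that ball. The two arguments of $J$ are then $CA$ and $CA'$ times test functions. For the same reason, for any $w$ with $|w|\le n$, we have $J(\varphi_wf,g)=0$ if $g$ is constant on $B(w,5r_w)$.

**Lemma 6.**

(a) *The support of $u$ lies in $\mathcal N(o)$. For a constant $k_0$, we have $\sum_{|w|=|o|+k_0}u(w)\ge c$.*

(b) *If $|x|+T\le n$, then $\sum_{w\in\mathrm{Ch}_T(x)}u(w)\ge c\,2^Tu(x)$, with $c$ independent of $T$.*

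(c) *There is a constant $T_0$ such that, if $u(x)>0$ and $|x|+T_0\le n$, one of the following holds:*

* *(i) there are $w,w'\in\mathrm{Ch}_{T_0}(x)$ with $d(w,w')>10\Lambda r_w$ and $u(w),u(w')\ge c\,u(x)$;*
* *(ii) there is $w\in\mathrm{Ch}_{T_0}(x)$ with $u(w)\ge2^{\beta'T_0}u(x)$.*

*Proof.* (a) If $u(y)>0$, the crossing meets $B(y,6r_y)$. So $2\Lambda r_y<d(y,\xi_0)\le6r_y+6r_o$. Hence $r_y<r_o$ and $d(y,o)\le6r_o$.

Take a $6/r_o$-Lipschitz function $g$ equal to $0$ on $B(\xi_0,r_o/6)$ and to $1$ outside $B(\xi_0,r_o/3)$. Then
$$1=J(1,g)=\sum_{|w|=|o|+k_0}J(\varphi_w,g).$$
For large $k_0$, only interior $w$ contribute. Apply (8).

(b) We may assume $x$ is interior. For test functions $f,g$ at $x$, write $J(f,g)=\sum_{w\in\mathrm{Ch}_T(x)}J(\varphi_wf,g)$. Apply (8) with $A=1$ and $A'=2^{-T}$.

(c) Let $T\ge3$ be large, put $r=2^{-T}r_x$, and let
$$H=\{w\in\mathrm{Ch}_T(x):u(w)\ge2^{-(s+1)T}u(x)\}.$$
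By (2), the sum of $u$ over $\mathrm{Ch}_T(x)\setminus H$ is at most $C2^{-T}u(x)$. By (b), $H$ is nonempty. If $\operatorname{diam}H>10\Lambda r$, then (i) holds. Otherwise $\#H\le C$; fix $w_0\in H$.

Let $f,g$ be test functions at $x$. Let $g_2$ be $g-g(w_0)$ truncated at $\pm(10\Lambda+5)2^{-T}$, and put $g_1=g-g_2$. Both are $1/r_x$-Lipschitz, and $g_1$ is constant on $B(w,5r)$ for each $w\in H$. By (8),
$$|J(f,g_1)|\le C2^{-T}\sum_{w\in\mathrm{Ch}_T(x)\setminus H}u(w)\le C4^{-T}u(x).$$
By (6) and (8), now with $A=C2^{-T}$,
$$|J(f,g_2)|=|J(g_2,f)|\le C4^{-T}\sum_{w\in\mathrm{Ch}_T(x)}u(w).$$
Hence $u(x)\le C4^{-T}\big(u(x)+\max_Hu\big)$. As $\beta'<2$, a large fixed $T=T_0$ gives (ii). ∎

Call $x$ *$R$-safe* if every $y$ with $D(x,y)\le R$ is interior and has $|y|<n$.

**Lemma 7.** *There is a constant $C_1$ such that, for any $R,\rho,e$ given by Lemma 5 and every $R$-safe $x$,*
$$u(x)\le C_1\sum_y\big(\rho(x^{-1}y)+e(x,y)\big)u(y).$$

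*Proof.* Write oriented simplices as wedge products of vertices, and put $P_k\xi=\sum_{y\in V_k}\varphi_y(\xi)\,y$. Define the prism
$$\pi_k(\xi,\xi')=P_k\xi\wedge P_{k+1}\xi\wedge P_{k+1}\xi'-P_k\xi\wedge P_k\xi'\wedge P_{k+1}\xi'.$$
Since the coefficients of each $P_k\xi$ sum to $1$, its boundary is
$$P_{k+1}\xi\wedge P_{k+1}\xi'-P_k\xi\wedge P_k\xi'+P_k\xi\wedge P_{k+1}\xi-P_k\xi'\wedge P_{k+1}\xi'.$$
The *sheet* of the crossing is the finite 2-chain
$$\Pi=\tfrac12\sum_{k<n}\sum_{i=1}^N\big(\pi_k(\xi_{i-1},\xi_i)-\pi_k(\xi_i,\xi_{i-1})\big).$$
By (G1), its simplices have uniformly bounded diameter. Since $P_0$ is constant and $P_n\xi_i=\xi_i$, telescoping gives
$$\partial\Pi=\sum_i\xi_{i-1}\wedge\xi_i+\sum_{k<n}\big(P_k\xi_0\wedge P_{k+1}\xi_0-P_k\xi_N\wedge P_{k+1}\xi_N\big).\tag{9}$$
The second sum involves only non-interior vertices.

The coefficient of a simplex $\sigma$ in $\pi_k(\xi,\xi')$ is a sum of boundedly many terms $\pm f(\xi)g(\xi')$. Here $f$ and $g$ are products of functions $\varphi_v$, and each vertex $v$ of $\sigma$ occurs in one of them. The simplex determines $k$. If $y\in\sigma$ is interior, (6) shows that the coefficient of $\sigma$ in $\Pi$ is the corresponding sum of terms $\pm J(f,g)$. By antisymmetry we may assume that $\varphi_y$ is a factor of $f$. So (8) gives
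$$|\Pi|(y)\le Cu(y)\qquad\text{for interior }y.\tag{10}$$

Now let $f,g$ be test functions at an $R$-safe vertex $x$. Put $\omega=\delta a_{f,g}$, and take $a$ from Lemma 5. The functions $\tilde f,\tilde g$ are supported in $\mathcal N(x)$, which consists of interior vertices. So (6) and (9) give $\langle\omega,\Pi\rangle=J(f,g)$. Safety and (9) give $\langle\delta a,\Pi\rangle=0$.

Every simplex in the support of $\omega-\delta a$ has an interior vertex. Therefore
$$|J(f,g)|\le\sum_{y\text{ interior}}|\omega-\delta a|(y)\,|\Pi|(y).$$
Apply Lemma 5 and (10). ∎

## 6. A potential

Lemma 7 involves vertices $y$ in every direction from $x$, but we can use only those with $y\prec x$. The next lemma deals with this. Its main point is (P3). By translation invariance, the contribution from the other directions grows only polynomially in $\ell^p(\mathrm{Ch}_T(x))$, whereas the total mass of $u$ there is at least $c2^Tu(x)$.

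**Lemma 8.** *For every $K\ge1$ there are $R$ and a $p$-tight kernel $t$, supported on pairs $y\prec x$ and independent of the crossing, with*
$$\sum_yt(x,y)^p\le1,\qquad t(x,y)t(y,z)\le t(x,z),\qquad t(x,y)\ge c(r_y/r_x)^\beta\ \text{ for }y\in\mathcal N(x),\tag{11}$$
*and with the following property. Put $S(x)=\sum_yt(x,y)u(y)$. For each crossing there is a function $\Psi\ge u$ on $V$ such that:*

* **(P1)** *$\Psi(x)\ge Ku(x)$ if $x$ is $R$-safe;*
* **(P2)** *$t(x,y)^2\Psi(y)\le\Psi(x)$;*
* **(P3)** *$\|\Psi\|_{\ell^p(\mathrm{Ch}_T(x))}\le CT^2\Psi(x)+C_TS(x)$ for every $T\ge1$;*
* **(P4)** *$\Psi(o)\le2S(o)$.*

*The constants $c,C,C_T$ are independent of $K$, and only $C_T$ depends on $T$.*

*Proof.* **Choice of constants.** For $\mu\in\ell^1(G)$, put
$$(A\mu)(z)=\lambda\sum_{w\ne1,\ (w|z)_1\le L_1}D(1,w)^{-2}\mu(w^{-1}z).$$
Fix $z'=w^{-1}z$. The condition on $w$ reads $(1|z')_{w^{-1}}\le L_1$, so $w^{-1}$ lies near $[1,z']$. There are at most $C$ such $w$ of each word length. We can therefore fix $\lambda\in(0,1)$ so that $\|A\|_{\ell^1\to\ell^1}\le1/4$.

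Put $m=2^{-p-2}$. Take $R,\rho,e$ from Lemma 5, and define
$$\mu_0=(C_1K\rho)^p,\qquad\tau(x,y)=c_0(r_y/r_x)^\beta+C_1Ke(x,y)\quad(y\in\mathcal N(x)),$$
with $\tau=0$ on other pairs. First choose $c_0$ small, independently of $K$, and then choose $\varepsilon$ small, so that
$$\|\mu_0\|_1\le m/2,\qquad\sum_y\tau(x,y)^p\le m,\qquad\tau(x,y)\le\lambda D(x,y)^{-2}.\tag{12}$$
This is possible because $\beta p>s$ and $e(x,y)\le\min(\varepsilon,C2^{-cD(x,y)})$. The kernel $\tau$ is $p$-tight.

**An invariant kernel.** The map $\mu\mapsto\mu_0+A\mu+\mu*\mu$ is monotone and preserves $\{\mu\ge0:\|\mu\|_1\le m\}$. Iterating it from $0$ gives a fixed point $\mu$ in this set. Put $\kappa(x,y)=\mu(x^{-1}y)^{1/p}$ for $x\neq y$, and $\kappa(x,x)=1$.

From $\mu\ge\mu*\mu$ we get $\kappa(x,y)\kappa(y,z)\le\kappa(x,z)$. From $\mu\ge A\mu$ and (4) we get
$$\sum_{w\in\mathcal N(x)}D(x,w)^{-2}\kappa(w,z)^p\le\lambda^{-1}\kappa(x,z)^p\qquad(z\not\prec x).\tag{13}$$

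**Definition of $t$ and $\Psi$.** For $z\prec x$, put
$$t_0(x,z)=\max\Big(\kappa(x,z),\ \sup_y\tau(x,y)\kappa(y,z)\Big).$$
This kernel is $p$-tight, and $\sum_zt_0(x,z)^p\le m+m(1+m)\le2^{-p}$. By Lemma 4, $t=t_0^*$ is $p$-tight and satisfies (11). Set
$$\Phi(x)=\sum_z\kappa(x,z)u(z),\qquad\Psi=\Phi+S.$$
Then $\Psi\ge u$. Lemma 7 gives (P1). Lemma 6(a) gives $\Phi(o)\le S(o)$, and hence (P4).

**Proof of (P3).** For $w\in\mathcal N(x)$, write $\Phi(w)=\Phi^{\rm out}(w)+\Phi^{\rm in}(w)$, summing over $z\not\prec x$ and $z\prec x$ respectively. Suppose $E\subset\mathcal N(x)$ lies within $D$-distance $l$ of $x$. Minkowski's inequality and (13) give
$$\|\Phi^{\rm out}\|_{\ell^p(E)}\le\lambda^{-1}l^2\,\Phi(x).\tag{14}$$
By the definition of $t$,
$$\tau(x,w)\Phi^{\rm in}(w)\le S(x),\qquad\tau(x,w)S(w)\le S(x).\tag{15}$$
On $\mathrm{Ch}_T(x)$ we have $D(x,w)\le CT$ and $\tau(x,w)\ge c_02^{-\beta T}$. So (14), (15) and (2) give (P3).

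**Proof of (P2).** Apply (14) to $E=\{y\}$. With (12) and (15), this gives $\tau(x,y)\Phi(y)\le\Psi(x)$. Also $\kappa(y,z)\Phi(z)\le\Phi(y)$ for all $y,z$. Hence $t_0(x,z)\Phi(z)\le\Psi(x)$.

Since $t_0(x,z)S(z)\le S(x)$, we obtain $t_0(x,z)\Psi(z)\le2\Psi(x)$. As $t_0\le1/2$, it follows that $t_0(x,z)^2\Psi(z)\le\Psi(x)$. Multiplying along chains gives (P2). ∎

## 7. Growing a tree in the sheet

Define
$$W(x)=u(x)^{1+\theta/p}\,\Psi(x)^{-\theta},$$
with $W(x)=0$ when $u(x)=0$. A *packing below $x$* is a set of pairwise apart vertices $y\prec x$ with $u(y)>0$. We shall replace a vertex by a packing below it without decreasing a weighted sum of $W$.

Call $y$ *terminal* if $u(y)>0$ and either $|y|>n-T_0$ or Lemma 6(c)(i) holds at $y$.

**Lemma 9.** *For every set $E$ of terminal vertices there is a pairwise apart set $\mathcal A$ with $\#\mathcal A\ge c\,\#E$, such that each $v\in\mathcal A$ satisfies $v\in\{y\}\cup\mathrm{Ch}_{T_0}(y)$ and $u(v)\ge c\,u(y)$ for some $y\in E$.*

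*Proof.* Suppose at least half the elements of $E$ have level greater than $n-T_0$. Each of these is apart from all but boundedly many of the others, so a greedy choice works.

Otherwise discard these elements. Each remaining $y$ has two children $y^1,y^2$ as in Lemma 6(c)(i). Process the vertices $y$ in order of decreasing level. If one of $y^1,y^2$ is apart from everything chosen so far, add it to $\mathcal A$. If not, reject $y$. It suffices to show that at most $C\,\#\mathcal A$ vertices are rejected. We use the counting argument familiar from well-separated pair decompositions.

Regard $\mathcal A$ as a subset of $Z$. Choose nested maximal $2^{-k}$-separated subsets $\mathcal A_0\subset\mathcal A_1\subset\cdots$ of it, and put $\mathcal A_k=\emptyset$ for $k<0$.

Let $y$ be rejected, and put $r=2^{-T_0}r_y$. Each $y^i$ is within $2\Lambda r$ of a point of $\mathcal A$, hence within $(2\Lambda+1)r$ of a point of $\mathcal A_{|y|+T_0}$. These last two points are distinct and lie within $Cr_y$ of $y$. So, for a constant $k_1$, they cannot both belong to $\mathcal A_{|y|-k_1}$.

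One of them therefore first appears in the nested sequence at an index in $(|y|-k_1,\ |y|+T_0]$. Charge $y$ to that point. By (2), each point is charged at most $C$ times. ∎

**Lemma 10.** *If $S(x)>0$, there is a packing $\mathcal A$ below $x$ with*
$$\sum_{y\in\mathcal A}t(x,y)^{1-4\theta}\,W(y)\ge c\,S(x)^{1+\theta/p}\,\Psi(x)^{-\theta},$$
*where $c$ is independent of $K$.*

*Proof.* Write $S=S(x)$ and $t_y=t(x,y)$. Start from any $y\prec x$ with $u(y)>0$, and apply Lemma 6(c)(ii) until a terminal vertex $y^*$ is reached. Then $y^*\in\{y\}\cup\mathcal N(y)$ and $u(y^*)\ge2^{\beta'i}u(y)$, where $i=|y^*|-|y|$. By (11),
$$t_yu(y)\le C2^{-(\beta'-\beta)i}\,t_{y^*}u(y^*).$$
Given $y^*$ and $i$, there are boundedly many possible $y$. Hence, for a constant $c_1$,
$$\sum_{y\text{ terminal}}t_yu(y)\ge c_1S.$$

Since $\sum t_y^p\le1$, the terms with $u(y)<\frac12c_1t_y^{p-1}S$ contribute at most $c_1S/2$. The other nonzero terms satisfy
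$$\tfrac12c_1t_y^{p-1}S\le u(y)\le S/t_y.$$
Sort them into classes by the conditions $t_y\in(2^{-j-1},2^{-j}]$ and $u(y)\in[\nu,2\nu)$, where $j\ge0$ and $\nu\in2^{\mathbb Z}$. There are at most $C(j+1)$ classes for each $j$. As $\sum_j(j+1)2^{-\theta j}<\infty$, some class $E$ contributes at least $c2^{-\theta j}S$. For this class,
$$\nu\,\#E\ge c\,2^{(1-\theta)j}S,\qquad\nu\ge c\,2^{-pj}S.$$

Let $\mathcal A$ be given by Lemma 9. Each $y\in\mathcal A$ has $u(y)\ge c\nu$ and, by (11), $t_y\ge c2^{-j}$. By (P2), $\Psi(y)\le C4^j\Psi(x)$. Consequently
$$t_y^{1-4\theta}W(y)\ge c\,2^{-(1-4\theta)j}\,\nu\,(2^{-pj}S)^{\theta/p}\,(4^j\Psi(x))^{-\theta}=c\,\nu\,2^{-(1-\theta)j}S^{\theta/p}\Psi(x)^{-\theta}.$$
Sum over $\mathcal A$, using $\#\mathcal A\ge c\,\#E$. ∎

**Proposition 11.** *One can choose $T$, $K$ and a $q$-tight kernel $b\ge\frac14t^{1-4\theta}$, supported on pairs $y\prec x$ and independent of the crossing, such that $\sum_yb(x,y)^q\le1/2$ for all $x$ and the following holds. If $x$ is $R$-safe, $|x|+T\le n$ and $u(x)>0$, there is a packing $\mathcal A$ below $x$ with*
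$$\sum_{y\in\mathcal A}b(x,y)W(y)\ge W(x).$$

*Proof.* Leave $T$ and $K$ free for the moment, and let $C_T$ be as in (P3).

*Case 1: $C_TS(x)\le\Psi(x)$.* By (2), $\mathrm{Ch}_T(x)$ is a union of at most $C$ pairwise apart sets, with $C$ independent of $T$. So Lemma 6(b) gives a packing $\mathcal A\subset\mathrm{Ch}_T(x)$ with $\sum_{\mathcal A}u\ge c2^Tu(x)$. By Hölder's inequality and (P3),
$$\Big(\sum_{\mathcal A}u\Big)^{1+\theta/p}\le\Big(\sum_{\mathcal A}W\Big)\|\Psi\|_{\ell^p(\mathcal A)}^{\theta}\le CT^2\,\Psi(x)^\theta\sum_{\mathcal A}W.$$
Hence
$$W(x)\le b_T\sum_{\mathcal A}W,\qquad b_T=CT^2\,2^{-(1+\theta/p)T}.$$
By (1) and (2), we can fix $T$, independently of $K$, so that $b_T^q\,\#\mathrm{Ch}_T(x)\le1/4$ for all $x$.

*Case 2: $C_TS(x)>\Psi(x)$.* By (P1), $S(x)\ge(K/C_T)u(x)$. Lemma 10 gives a packing with
$$\sum_{y\in\mathcal A}t(x,y)^{1-4\theta}W(y)\ge c\,(K/C_T)^{1+\theta/p}\,W(x).$$
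Fix $K$ so that the right side is at least $4W(x)$.

Now put
$$b(x,y)=\max\big(b_T\mathbf 1_{\mathrm{Ch}_T(x)}(y),\ \tfrac14t(x,y)^{1-4\theta}\big).$$
Since $(1-4\theta)q\ge p$ and $t\le1$, this kernel is $q$-tight and $\sum_yb(x,y)^q\le1/4+1/4$. ∎

## 8. End of the proof of Theorem 2

The data $T,K,R,b$ are now fixed. Constants $C',c'$ may depend on them, but not on $o$, $n$ or the crossing. Put $B=b^*$, which is $q$-tight by Lemma 4.

By (7) and (G1), there is an integer $R_1\ge T$ with the following property. If $y$ is interior, $x\prec y$, and $|y|+R_1\le|x|\le n-R_1$, then $x$ is $R$-safe.

Lemma 6(a) and (11) give $S(o)\ge c$. By Lemma 10 and (P4), there is a packing $\mathcal A$ below $o$ with
$$\sum_{y\in\mathcal A}B(o,y)W(y)\ge c'.\tag{16}$$

First replace each $y\in\mathcal A$ of level at most $n-R_1$ by a vertex $y'\in\mathrm{Ch}_{R_1}(y)$ with $u(y')\ge c'u(y)$. Such a vertex exists by Lemma 6(b). By (11) and (P2), we have $b(y,y')W(y')\ge c'W(y)$. So (16) survives this single round of replacements, with a smaller $c'$.

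Every member of the new packing, and every descendant of a member, is $R$-safe if its level is at most $n-R_1$. As long as a member $x$ of such a level remains, replace it by the packing from Proposition 11. The family stays pairwise apart, so no vertex is counted twice. The sum in (16) does not decrease, because $B(o,y)\ge B(o,x)b(x,y)$.

Levels increase and $u$ has finite support, so the process stops. We obtain a packing that satisfies (16) and has all its levels in $(n-R_1,n]$.

At these levels $u(y)\le C'$, because the $\xi_i$ are distinct points of $V_n$ and boundedly many lie in $B(y,6r_y)$. Since $\Psi\ge u$, it follows that $W(y)\le u(y)^{1+\theta/p-\theta}\le C'$. Moreover, $W(y)=0$ unless the crossing meets $B(y,6r_y)$.

For $v\in V_n$, define
$$\alpha(v)=C'\sum_{\substack{n-R_1<|y|\le n\\ d(y,v)<6r_y}}B(o,y).$$
This function does not depend on the crossing. For $C'$ large enough, (16) gives $\sum_i\alpha(\xi_i)\ge1$ for every crossing at $o$ of level $n$. Each $v$ involves boundedly many $y$, and conversely, so
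$$M(o,n)\le\sum_v\alpha(v)^q\le C'\sum_{|y|>n-R_1}B(o,y)^q.$$
By $q$-tightness, the right side tends to $0$ as $n-|o|\to\infty$, uniformly in $o$. The criterion gives $Q\le q$, contradicting $q<Q$. ∎
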